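\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bR}{\mathbb R}
\newcommand{\bM}{\mathbb M}
\newcommand{\bI}{\mathbb I}
\newcommand{\bB}{\mathbb B}
\newcommand{\Lb}{\underline L}
\newcommand{\chib}{\underline\chi}
\newcommand{\thb}{\underline\theta}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
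\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On the worldtube--nullcone problem for the vacuum Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the worldtube--nullcone problem for the vacuum Einstein equations is locally well-posed in $C^\infty$, with free data. One prescribes the conformal metric of the cuts on the cone and on the tube, together with the lapse and the Bondi--Sachs function $\beta$ on the tube. The areal radius of the tube is an unknown. No symmetry, smallness, convexity or higher order corner condition is assumed, and the solution is geometrically unique. If the radius is prescribed in place of the lapse, we show that the problem is ill-posed already at Minkowski space.
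\end{abstract}

\maketitle

\section{Introduction}

The worldtube--nullcone problem asks for a solution of the vacuum Einstein equations $\Ric_g=0$ outside a timelike tube, given data on the tube and on one outgoing null hypersurface. Fix a closed surface $\Si$ with an area form, and let $M=[0,\infty)\times[0,\infty)\times\Si$, with coordinates $(u,s,x^A)$. The \textit{tube} $\cC=\{s=0\}$ and the \textit{cone} $\cN=\{u=0\}$ meet at the corner $\Si$. The level sets of $u$ in $\cC$ are its \textit{cuts}. A metric is in \textit{null gauge} if
\be\label{null}
g=-V\,du^2-2\,du\,ds+\g_{AB}(dx^A-W^Adu)(dx^B-W^Bdu),
\ee
with $\g$ positive definite and $V>0$ on $\cC$, cf.~\cite{W13}. Define $r,\s,\beta,\zeta$ by
\[
\g=r^2\s,\qquad \p_sr=e^{-2\beta},\qquad \zeta_A=-\tfrac12\g_{AB}\,\p_sW^B,
\]
where $\s$ has the fixed area form and $\p_sr$ is assumed positive. Using $r$ as a coordinate in place of $s$ turns \eqref{null} into the metric of Bondi and Sachs \cite{BBM}, \cite{Sachs}. On $\cC$, the fields $\sqrt V$ and $-W$ are the lapse and shift of the induced metric. A prescribed shift can be removed by relabelling the cuts, so we ask that $W=0$ on $\cC$.

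The problem was formulated by Tamburino and Winicour \cite{TW} in 1966, and it underlies the characteristic method in numerical relativity \cite{W12}, \cite{MW}. Six of the field equations, the \textit{main equations}, are integrated along the null rays starting from the values of $\s,r,\beta,V,W,\zeta$ on $\cC$. Three others, the \textit{supplementary conditions}, constrain these values. They contain $\p_s\s|_\cC$, which is an output of the main equations, so they cannot be solved in advance. The question is which data may be given freely so that the coupled system has a unique solution.

\subsection{A well-posed problem}
The two neighboring problems have an established theory. For data on two null hypersurfaces there are the theorems of Rendall \cite{Rendall} and Luk \cite{Luk}. For a spacelike initial surface with timelike boundary there are those of Friedrich--Nagy \cite{FN}, Kreiss--Reula--Sarbach--Winicour \cite{KRSW}, Fournodavlos--Smulevici \cite{FS} and An--Anderson \cite{AA}, \cite{AA2}. With data on a tube and a cone, well-posedness was proved by Balean \cite{Balean} for the linear wave equation and by Kreiss--Winicour \cite{KW} for quasilinear wave equations. The gravitational case is left open in \cite{KW} and \cite{W12}.

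Work on the gravitational case has concentrated on the main equations. Frittelli--Lehner \cite{FL} treat them in the analytic class. Giannakopoulos--Hilditch--Zilh\~ao \cite{GHZ} show that their usual reductions are only weakly hyperbolic. Ripley \cite{Ripley} finds a symmetric hyperbolic system by adding curvature variables, and Gundlach \cite{Gundlach} finds one for a linearization of the metric equations. The latest contribution known to us is the preprint of Santos \cite{Santos} on symmetric hyperbolicity of the Bondi--Sachs evolution, whose details we have not been able to consult. The supplementary conditions were studied by Winicour \cite{W11} as a system on the tube, with the fields that couple them to the bulk regarded as known. We know of no existence theorem for the coupled problem with free smooth data. Hyperbolicity of the main equations does not decide it: Theorems \ref{exist} and \ref{ill} below concern the same equations in the same gauge, and reach opposite conclusions.

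Our approach comes from An--Anderson \cite{AA}. They read the boundary data in a gauge which the metric determines equivariantly, and which is independent of the gauge used to solve the equations. In it they prescribe only the conformal class of the cuts and one mean curvature, and leave the area element free. We use the null gauge for the first purpose only, and never solve an evolution problem in it. The mean curvature will be the null expansion $\theta=2e^{-2\beta}/r$.

\begin{Definition}\label{gauge}
Let $g$ be a metric for which $\cC$ is timelike and its cuts are spacelike. Along $\cC$, let $L$ be the future null normal to the cuts which points into $M$ and satisfies $g(L,\p_u)=-1$. The \textit{associated gauge} of $g$ is the map
\[
\Phi_g(u,s,x)=\exp_{(u,0,x)}(sL).
\]
\end{Definition}

By the Gauss lemma $\Phi_g^*g(\p_s,\cdot)=-du$, so $\Phi_g^*g$ is in null gauge near $\cC$. If $g$ is already in null gauge, then $L=\p_s$ and $\Phi_g$ is the identity.

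\begin{Definition}\label{data}
\textit{Boundary data} $\bB=(\s_\cC,N,\beta_\cC)$ consist of a family of metrics $\s_\cC(u)$ on $\Si$ and functions $N>0$, $\beta_\cC$, given for $0\le u\le u_0$. \textit{Initial data} $\bI=(\s_\cN,r_0,r_1,\zeta_0)$ consist of a family of metrics $\s_\cN(s)$, $0\le s\le s_0$, and of functions $r_0>0$, $r_1$ and a 1-form $\zeta_0$ on $\Si$. All are smooth, and the metrics have the fixed area form. The data are \textit{admissible} if $\s_\cN(0)=\s_\cC(0)$ and the solution of
\be\label{ray}
\p_s^2r+\tfrac18|\p_s\s_\cN|^2_{\s_\cN}\,r=0,\qquad r|_{s=0}=r_0,\quad \p_sr|_{s=0}=e^{-2\beta_\cC}|_{u=0},
\ee
has $\p_sr>0$ on $[0,s_0]$.
\end{Definition}

The last condition always holds for small $s_0$. It is also automatic if $\s_\cN$ is given as a function of $r$, as in \cite{BBM}, \cite{Sachs}, since \eqref{ray} then becomes $\p_r\beta=\frac r{16}|\p_r\s_\cN|^2$. We seek $g$ in null gauge with
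\be\label{problem}
\begin{cases}
\Ric_g=0,\\
\s=\s_\cC,\ \ V=N^2,\ \ W=0,\ \ \beta=\beta_\cC&\text{on }\cC,\\
\s=\s_\cN&\text{on }\cN,\\
r=r_0,\ \ \p_ur=r_1,\ \ \zeta=\zeta_0&\text{on }\Si,
\end{cases}
\ee
on a region $\cT_{\e,s_0}=\{u+\e s\le\e s_0\}\subset M$. This region contains the whole given part of the cone.

\begin{Theorem}[Well-posedness]\label{exist}
For any admissible $(\bI,\bB)$ and all sufficiently small $\e>0$, the problem \eqref{problem} has exactly one smooth solution in null gauge on $\cT_{\e,s_0}$. The same $\e$ serves for all admissible data in a $C^\infty$ neighborhood of $(\bI,\bB)$. There the solution depends continuously on the data in $C^\infty$, and smooth curves of data give smooth curves of solutions.
\end{Theorem}

\subsection{Geometric uniqueness}
By a \textit{tube--cone spacetime} we mean a smooth time-oriented vacuum spacetime with corner, bounded by a timelike and a null hypersurface which issue to the future from a spacelike copy of $\Si$, the null one having positive expansion there. No coordinates are given. On the tube, let $u$ be proper time along the geodesics of the induced metric normal to $\Si$, and keep $x$ constant along them. Definition \ref{gauge} then gives a map $\Phi_g$ near the corner. Take as fixed area form the one induced on $\Si$. The data of $\Phi_g^*g$ have $N=1$ and $r_0=1$, and we set
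\[
\mathsf D(g)=(\s_\cC,\beta_\cC,\s_\cN,r_1,\zeta_0).
\]

\begin{Theorem}[Geometric uniqueness]\label{geom}
The map $\mathsf D$ induces a bijection between isometry classes of germs at the corner of tube--cone spacetimes and $\mathrm{Diff}(\Si)$-orbits of germs of data $(\s_\cC,\beta_\cC,\s_\cN,r_1,\zeta_0)$. The only conditions on the data are that $\s_\cC(0)=\s_\cN(0)$ and that all $\s_\cC(u),\s_\cN(s)$ have the same area form.
\end{Theorem}

\subsection{Further remarks}
In Bondi--Sachs coordinates the tube is usually placed at a given radius. The supplementary conditions then appear as evolution equations for $V$ and $\zeta$. This suggests, still with $W=0$ on $\cC$, the data
\[
\mathbf d(g)=\big((\s,r,\beta)|_\cC,\ \s|_\cN,\ (V,\zeta)|_\Si\big).
\]
The next result shows that Theorem \ref{exist} fails for this choice.

\begin{Theorem}[Prescribed radius]\label{ill}
Let $\Si=S^2$, and let $g_M$ be the Minkowski metric outside the unit cylinder: $V=1$, $W=0$, $r=1+s$, $\s$ round. Consider the problem with data $\mathbf d$.
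\begin{enumerate}
\item For each $l\ge2$, its linearization at $g_M$ has a nonzero solution of angular momentum $l$, with zero data on $\cC$, which is proportional to $e^{\lambda_lu}$, where $0<\frac12l(l+1)-\lambda_l<1$.
\item For some smooth initial data, with $\dot\s=0$ on $\Si$ and zero data on $\cC$, the linearized problem has no smooth solution in any neighborhood of $\Si$.
\item Fix $s_0$ and a small $\e$. For any $k$ and $C$, every $C^\infty$ neighborhood of $g_M$ on $\cT_{\e,s_0}$ contains a vacuum metric $g$ in null gauge, with $W=0$ on $\cC$, such that
$\sup_\cC|V-1|>C\,\|\mathbf d(g)-\mathbf d(g_M)\|_{C^k}$.
\end{enumerate}
\end{Theorem}

Informally, the two problems differ by a sign. When $r$ and $\beta$ are given, one supplementary condition contains the backward heat operator $\theta\p_uV+\Delta_\g V$. (Boundary equations of such a parabolic kind also occur in Bartnik's related gauge \cite{Bartnik}.) When $N$ and $\beta$ are given, a normal displacement $X$ of the tube is governed by the forward operator $\theta\p_uX-\Delta_\g X$.

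The estimates of \cite{AA} do not apply here. The expansion is not among the mean curvatures allowed there, and fixing the lapse and shift leads to Neumann rather than Sommerfeld conditions. The main new step is an estimate for the resulting hyperbolic--parabolic system, Proposition \ref{basic}. Several other devices are borrowed. A normal displacement as an extra unknown, together with the Nash--Moser theorem, is used in \cite{AA2} for Dirichlet data under a convexity assumption. A cancellation of boundary terms similar to that in Lemma \ref{wave} occurs in \cite{FS}. The use of a formal solution along the cone follows \cite{Rendall}, and the auxiliary 1-form $Z$ is that of \cite{Z4}. Our results are local in $u$, concern compact parts of the cone, and allow a finite loss of derivatives.

\medskip

In \S2 we construct formal solutions, set up an expanded system and linearize it. The linear estimates are proved in \S3. Theorems \ref{exist} and \ref{geom} are proved in \S4, and Theorem \ref{ill} in \S5. The Appendix, \S6, contains a trace lemma and the linearization formulas.

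\section{The null gauge and the expanded system}

\subsection{Formal solutions}
For a metric \eqref{null} put $L=\p_s$, $\Lb=\p_u+W-\frac12V\p_s$ and
\[
\chi=\tfrac12\p_s\g,\qquad \chib=\tfrac12(\p_u+\cL_W)\g-\tfrac12V\chi,\qquad \theta=\tr_\g\chi,\qquad \thb=\tr_\g\chib,\qquad\kappa=\tfrac12\p_sV .
\]
Throughout, $D$ denotes differentiation tangent to $\Si$. Let $K$ be the Gauss curvature of $\g$. With free slots tangent to $\Si$, the null structure equations read
\begin{align}
\Ric(L,L)&=-\p_s\theta-|\chi|^2,\label{E1}\\
\Ric(L,\cdot)&=-\p_s\zeta-\theta\zeta+\dv_\g\chi-D\theta,\label{E2}\\
\Ric(\cdot,\cdot)&=2\p_s\chib-2(\chi\chib+\chib\chi)+\theta\chib+\thb\chi+K\g+2\,\mathrm{sym}\,D\zeta-2\zeta\otimes\zeta,\label{E3}\\
\Ric(\Lb,\Lb)&=-\Lb\,\thb-\kappa\thb-|\chib|^2+\tfrac12\Delta_\g V-\langle\zeta,DV\rangle,\label{E4}\\
\Ric(\Lb,\cdot)&=(\p_u+\cL_W-\tfrac12V\p_s)\zeta+\thb\zeta+\dv_\g\chib-D\thb+D\kappa-\tfrac12\chi(DV,\cdot).\label{E5}
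\end{align}
The main equations are the vanishing of \eqref{E1}--\eqref{E3}. The supplementary conditions are the vanishing of \eqref{E4}--\eqref{E5} on $\cC$. Call a smooth field \textit{flat} if it vanishes to infinite order at $u=0$. Flat fields are extended by zero to $u<0$.

\begin{lemma}\label{formal}
For admissible data, \eqref{problem} has a unique solution as a formal power series in $u$ with coefficients smooth on $[0,s_0]\times\Si$. The coefficients depend smoothly on the data. A solution in null gauge of the linearized problem with zero data is flat.
\end{lemma}

\begin{proof}
Let $\g_{(j)}$ denote $\p_u^j\g$ at $u=0$, and similarly for other fields. Suppose we know $\g_{(i)}$ for $i\le j$ and $V_{(i)},W_{(i)}$ for $i<j$, as well as the corner values of $r_{(i)}$ for $i\le j+1$ and of $\zeta_{(i)}$ for $i\le j$. For $j=0$ this holds by the data and \eqref{ray}, which is \eqref{E1}.

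The $j$-th $u$-derivative of \eqref{E2} is a linear ODE in $s$ for $\zeta_{(j)}$. Its solution and the condition $W|_\cC=0$ determine $W_{(j)}$. The $j$-th derivative of \eqref{E3} is a linear ODE for $\chib_{(j)}$, whose initial value is known since $2\chib=\p_u(r^2\s_\cC)-N^2\chi$ on $\cC$. By the definition of $\chib$,
\[
\g_{(j+1)}=V_{(j)}\chi+\text{known terms},\qquad \theta_{(j+1)}=\tfrac12\p_s(\theta V_{(j)})+\text{known terms}.
\]
Hence the $(j+1)$-st derivative of \eqref{E1} is a second order linear ODE for $V_{(j)}$, with leading coefficient $-\frac12\theta\ne0$. The conditions $V=N^2$ and $r\theta=2e^{-2\beta_\cC}$ on $\cC$ fix $V_{(j)}$ and $\p_sV_{(j)}$ at $s=0$. This determines $V_{(j)}$ and $\g_{(j+1)}$. Finally, $\thb=2\p_u\log r-N^2e^{-2\beta_\cC}/r$ on $\cC$. So the $j$-th derivatives of \eqref{E4} and \eqref{E5} at the corner determine $r_{(j+2)}$ and $\zeta_{(j+1)}$ there. This completes the induction, which applies equally to the linearized equations.

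The other field equations follow by the classical argument \cite{Sachs}, applied to formal series. The main equations imply that the Einstein tensor satisfies $G(L,\cdot)=0$ and $G_{AB}=-\frac12R\g_{AB}$. The Bianchi identity gives $0=\langle G,\nabla L\rangle=-\frac12R\theta$, so $R=0$. It then gives $(\p_s+\theta)\Ric(\Lb,\p_A)=0$ and, once these components vanish, $(\p_s+\theta)\Ric(\Lb,\Lb)=0$. All of them vanish at $s=0$.
\end{proof}

\subsection{The expanded system}\label{setting}
Let $\bM=\bR\times[0,\infty)\times\Si$, with boundary still called $\cC$. A \textit{background} is a smooth metric $g_0$ in null gauge on $\bM$, with $W=0$ on $\cC$, which equals $-du^2-2du\,ds+\g_*$ outside a compact set. Here $\g_*$ is a fixed metric on $\Si$. Write $V|_\cC=N^2$, and take $\e_0\in(0,1)$ with $\e_0V<1$ everywhere. Choose a smooth $\omega$ with $\omega(0)=0$, $\omega'(0)=1$, $0\le\omega'\le1$ and $\omega'=0$ on $[1,\infty)$. Set
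\be\label{time}
t=u+\e_0s+(N^{-2}-\e_0)\,\delta\,\omega(s/\delta).
\ee
Then $\p_st\ge\e_0$, $V\p_st\le1+O(\delta)$ and $g_0^{-1}(dt,dt)=-2\p_st+V(\p_st)^2+O(\delta)$. So $t$ is a time function for small $\delta>0$. It equals $u$ on $\cC$, and its level sets are orthogonal to $\cC$. We work on a compact region
\[
\Omega=\{u\ge0,\ t\le t_1\}\qquad\text{such that }\theta>0\text{ on }\cC\cap\Omega .
\]

Now let $g$ be any metric near $g_0$, not necessarily in null gauge. Write its induced metric on $\cC$ as $-N_g^2du^2+r_g^2\,\s_g(dx-W_gdu,\,dx-W_gdu)$, and put $\g=r_g^2\s_g$. Let $T$ be the future unit normal to the cuts within $\cC$, and $n$ the unit normal to $\cC$ pointing into $\bM$. Then $L=N_g^{-1}(T+n)$, and $\theta_g=\tr_\g\nabla L$. Put
\[
\cB(g)=(N_g,\,W_g,\,\s_g,\,r_g\theta_g).
\]
We identify a metric $\s$ having the fixed area form with the trace-free endomorphism $\log(\s_*^{-1}\s)$, for one such metric $\s_*$. Then $\cB$ takes values in a vector space. The value $\cB(\Psi^*g)$ depends only on $g$ and on the embedding $\Psi|_\cC$. In particular,
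\be\label{inv}
\cB(\Phi_g^*g)=\cB(g).
\ee

The expanded system has as second unknown a 1-form $Z$, all of whose components vanish on $\cC$. With $\delta_g^*Z=\mathrm{sym}\,\nabla Z$, it is
\be\label{exp}
\cA(g,Z):=\big(\Ric_g+\delta_g^*Z,\ \cB(g)\big)=(0,\mathbf b),\qquad \mathbf b=(N,0,\s_\cC,2e^{-2\beta_\cC}).
\ee
No gauge condition is imposed on $g$. We will need only a right inverse of the linearization $\cA'$.

\subsection{Linearization}
The symbol $\cO(\cdots)$ denotes an expression linear in its arguments, with smooth coefficients. Let $\Box=\nabla^\mu\nabla_\mu$ and $\bar h=h-\frac12(\tr_gh)g$. Let $e=g+2T^\flat\otimes T^\flat$, restricted to $n^\perp=T\cC$; this is a Riemannian metric. Define
\[
\Pi h=\bar h|_{n^\perp}+\tfrac13\bar h(n,n)\,e .
\]
Given a symmetric tensor $h$ on $\Omega$ and a function $X$ on $\cC\cap\Omega$, extend $X$ and the components of $n$ independently of $s$, and set
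\be\label{ansatz}
\dot g=h+\cL_{Xn}g,\qquad \dot Z=-\dv\bar h+\cL_{Xn}Z.
\ee
We normalize this splitting by requiring
\be\label{norm}
h(n,n)+\tfrac12\tr_\g h=0\quad\text{on }\cC .
\ee

\begin{proposition}\label{lin}
The conditions $\cA'(\dot g,\dot Z)=y$, $\dot Z|_\cC=0$ and \eqref{norm} are equivalent to a system
\begin{align}
\Box h+\cO(\nabla h,h)+\cO(dX,X)&=F\quad\text{in }\Omega,\label{L1}\\
\Pi h+\cO(X)&=a\quad\text{on }\cC,\label{L2}\\
\dv\bar h+\cO(X)&=b\quad\text{on }\cC,\label{L3}\\
\vartheta\,\p_uX-\Delta_\g X+\cO(DX,X)+\cO(\nabla_Lh,Dh,h)&=c\quad\text{on }\cC.\label{L4}
\end{align}
Here $\vartheta=\theta_g$, $b=0$, and $(F,a,c)$ is pointwise linear in $y$. The coefficients are smooth functions of finitely many derivatives of $(g,Z)$.
\end{proposition}

\begin{proof}
One has $\Ric'(h)=-\frac12\Box h+\delta_g^*\dv\bar h+\cO(h)$. By covariance, the Lie derivatives in \eqref{ansatz} contribute $\cL_{Xn}(\Ric_g+\delta_g^*Z)=\cO(dX,X)$. This gives \eqref{L1}. As $Z=0$ on $\cC$, we have $\cL_{Xn}Z=X\nabla_nZ$ there, which gives \eqref{L3}.

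The restriction of $\cL_{Xn}g$ to $T\cC$ is $\cO(X)$. So the variations of $N_g,W_g,\s_g$ prescribe $h(T,T)$, $h(T,\p_A)$ and the trace-free part of $h_{AB}$, up to $\cO(X)$. Suppose these five components vanish and \eqref{norm} holds. Then $h_{AB}=\varphi\g_{AB}$ and $h(n,n)=-\varphi$ for some $\varphi$. Hence $\bar h|_{n^\perp}=\frac12\varphi e$ and $\bar h(n,n)=-\frac32\varphi$, so $\Pi h=0$. Since $\Pi$ has rank six, it differs from these six quantities by an isomorphism. This gives \eqref{L2}. Equation \eqref{L4} follows from \eqref{th1} and \eqref{th2}.
\end{proof}

We write \eqref{L1}--\eqref{L4} as $\cP w=f$, with $w=(h,X)$ and $f=(F,a,b,c)$. It will be important that $h$ is differentiated in \eqref{L4} only along $L$ and along the cuts.

\section{Analysis of the linearized system}

We first study \eqref{L1}--\eqref{L4} on all of $\bM$, under the following assumptions. The metric $g$ is smooth, close to $g_0$ in $C^{k_0}$, and in null gauge for $u\le0$. The function $\vartheta$ has a positive lower bound. The fields $g-g_0$, $\vartheta-1$ and the coefficients of the $\cO$ terms are smooth, bounded in $C^{k_0}$, and supported in a fixed compact set. Here $k_0$ is a large absolute constant. Constants depend only on these bounds, and not on the parameter $\tau\ge1$.

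For fields on $\bM$ and on $\cC$ respectively, put
\[
\|v\|_m=\sum_{j\le m}\tau^{m-j}\|e^{-\tau t}\p^jv\|_{L^2(\bM)},\qquad
|v|_m=\|\rho^m(e^{-\tau u}v)\|_{L^2(\cC)},\quad \rho^2=\tau^2-\p_u^2-\Delta_{\g_*}.
\]
Let $H^\infty_\tau$ be the space where all these norms are finite. The trace theorem and its right inverse hold uniformly in $\tau$. Also $|v|_m\le\tau^{m-m'}|v|_{m'}$ for $m\le m'$. On $\cC$ we need two further norms,
\[
[v]=|v|_1+|D^2v|_0,\qquad |v|_*=\inf\big\{[v']+|v''|_{3/2}\ :\ v=v'+v'',\ \ v',v''\in H^\infty_\tau\big\}.
\]
Multiplication by a $C^2$ bounded function is bounded in both. The inequality $k\rho^{1/2}\le\rho+k^2$, with $k^2=-\Delta_{\g_*}$, gives
\be\label{star}
|v|_1+|Dv|_{1/2}\le C|v|_*\le C[v].
\ee

\begin{lemma}\label{wave}
There is $\tau_0$ such that, for $\tau\ge\tau_0$, solutions $h\in H^\infty_\tau$ of
\be\label{W}
\Box h+\cO(\nabla h,h)=F,\qquad \Pi h|_\cC=a,\qquad \dv\bar h|_\cC=b
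\ee
satisfy
\be\label{West}
\tau\|h\|_1+\|\Box h\|_0\le C\big(\|F\|_0+|a|_{3/2}+|b|_{1/2}\big).
\ee
If $F,a,b$ are smooth with compact support in $\{u\ge0\}$, there is a solution supported in $\{u\ge0\}$ which lies in $H^\infty_\tau$ for all $\tau\ge\tau_0$.
\end{lemma}

\begin{proof}
The boundary conditions can be met by choosing $h$ and $\nabla_nh$ on $\cC$. By the trace theorem we may therefore assume $a=b=0$. Extend $T,n$ to an orthonormal pair on $\bM$. For $g_0$ this can be done with $T$ normal to the level sets of $t$, and for $g$ we take a nearby pair. Set
\[
\psi=\bar h(n,n),\qquad q=\sqrt3\,\big(\text{the part of }\bar h(n,\cdot)^\sharp\text{ in }n^\perp\big),\qquad\Psi=(\psi,q),
\]
with $|\Psi|^2=\psi^2+e(q,q)$, and use a connection preserving this norm. The pair $(\Pi h,\Psi)$ determines $h$, and solves wave equations coupled only at lower order.

On $\cC$ we have $\bar h|_{n^\perp}=-\frac13\psi e$. Up to terms of order zero in $\Psi$, the condition $\dv\bar h=0$ thus becomes
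\[
\nabla_n\psi=-\tfrac1{\sqrt3}\nabla_iq^i,\qquad \nabla_nq^i=\tfrac1{\sqrt3}e^{ij}\nabla_j\psi,
\]
where $i,j$ refer to $n^\perp$. The terms of order zero are removed by multiplying $\Psi$ by an automorphism equal to the identity on $\cC$, with suitable normal derivative. The conditions then read $\nabla_n\Psi=J^i\nabla_i\Psi$, and each $J^i$ is \textit{skew-symmetric}. Put
\[
Q^{\mu\nu}=g^{\mu\nu}I-n^\mu J^\nu+n^\nu J^\mu .
\]
The transpose of $Q^{\mu\nu}$ is $Q^{\nu\mu}$. The operator $\nabla_\mu Q^{\mu\nu}\nabla_\nu$ has principal part $\Box$, and the boundary condition is its natural one, $n_\mu Q^{\mu\nu}\nabla_\nu\Psi=0$. Hence the current
\[
S^\mu=\langle Q^{\mu\nu}\nabla_\nu\Psi,\nabla_T\Psi\rangle-\tfrac12T^\mu\langle Q^{\alpha\nu}\nabla_\nu\Psi,\nabla_\alpha\Psi\rangle
\]
has no flux through $\cC$, and $|\dv S|\le C(|F|+|\nabla h|+|h|)(|\nabla h|+|h|)$. With $A$ running over an orthonormal basis of $\{T,n\}^\perp$,
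\[
2g(S,T)=|\nabla_T\Psi|^2+|\nabla_n\Psi|^2+\sum_A|\nabla_A\Psi|^2-2\langle\nabla_n\Psi,J^A\nabla_A\Psi\rangle .
\]
This is positive definite in $\nabla\Psi$, because
\[
|J^A\nabla_A\Psi|^2=\tfrac13(\nabla_Aq^A)^2+\tfrac13\sum_A(\nabla_A\psi)^2\le\tfrac23\sum_A|\nabla_A\Psi|^2 .
\]
So $-dt(S)$ is positive definite for $g_0$, and for $g$ near $g_0$. Add the usual current of $\Pi h$, which has no flux since $\Pi h|_\cC=0$. Integrating against $e^{-2\tau t}$, and using $\tau\|h\|_0\le C\|\p_uh\|_0$, gives $\tau\|h\|_1^2\le C(\|F\|_0+\|h\|_1)\|h\|_1$. This proves \eqref{West}.

We have put \eqref{W} in the form of a symmetric second order hyperbolic system with positive energy, with Dirichlet conditions on some components and natural conditions on the others. For such systems, smooth data vanishing in the past give a smooth solution vanishing in the past. This is classical (Galerkin's method, differentiation in time and elliptic regularity), cf.~\cite{Koch}. The solution vanishes for $t\le0$, and hence for $u\le0$ by finite speed of propagation. For large $t$ the data vanish and the coefficients are independent of $u$. So the energies of all $\p_u^jh$ have a common exponential growth bound. Elliptic regularity on the level sets of $t$ then gives $h\in H^\infty_\tau$ for $\tau\ge\tau_0$.
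\end{proof}

The estimate \eqref{West} does not control $\nabla h$ in $L^2(\cC)$. The next lemma, proved in \S\ref{apptrace}, says that the defect lies where $\Delta_\g$ is elliptic.

\begin{lemma}\label{trace}
Let $h\in H^\infty_\tau$, and let $v=\cO(\nabla h,h)|_\cC$ be a scalar. Then $v=v'-\Delta_\g v''$ with $v',v''\in H^\infty_\tau$ and
\[
|v'|_0+|v''|_{3/2}\le C\tau^{-1/2}\big(\tau\|h\|_1+\|\Box h\|_0\big).
\]
\end{lemma}

\begin{proposition}\label{basic}
For large $\tau$, solutions of \eqref{L1}--\eqref{L4} in $H_\tau^\infty$ satisfy
\be\label{main}
\|h\|_1+|X|_*\le C\tau^{-1/2}\big(\|F\|_0+|a|_*+|b|_{1/2}+|c|_{1/2}\big).
\ee
\end{proposition}

\begin{proof}
Let $R$ be the expression in parentheses. Moving the $X$ terms of \eqref{L1}--\eqref{L3} to the right side changes $R$ by at most $C|X|_*$, which can be absorbed for large $\tau$. So we may assume these terms are absent. Write $a=a'+a''$ with $[a']+|a''|_{3/2}\le2|a|_*$.

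We first remove $a'$ by means of an outgoing wave. The map $\Pi$ is an isomorphism on the six-dimensional space of tensors with $\bar h(L,\cdot)=0$. Indeed, these satisfy $\bar h(T,\cdot)=-\bar h(n,\cdot)$, so $\bar h(T,T)=\bar h(n,n)$. If $\Pi h=0$, then also $\bar h(T,T)=-\frac13\bar h(n,n)$. Thus $\bar h(n,n)=0$, $\bar h|_{n^\perp}=0$, and finally $\bar h=0$. Define $h'$ on $\cC$ by
\[
\Pi h'=a',\qquad \bar h'(L,\cdot)=0 .
\]
On $\{s\le1\}$ the map $\Phi_g$ is an embedding close to the identity. In the coordinates it defines, extend the components of $h'$ independently of $s$, and multiply by a cutoff in $s$. In these coordinates
\[
g^{-1}=-2(\p_u+W)\p_s+V\p_s^2+\g^{-1}.
\]
So $\Box h'$ contains neither $\p_u^2a'$ nor $\p_uDa'$. Since $t\ge u+\frac12\e_0s$ there,
\be\label{out}
\|h'\|_1+\|\Box h'\|_0\le C\tau^{-1/2}[a'] .
\ee
The only $u$-derivative in $(\dv\bar h')_\nu$ is $-\p_u\bar h'_{s\nu}$, which vanishes on $\cC$. Therefore
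\be\label{out2}
\dv\bar h',\ \ \nabla_Lh',\ \ Dh'\ =\ \cO(Da',a')\quad\text{on }\cC .
\ee

The remainder $h''=h-h'$ has $\Pi h''=a''$. By \eqref{star}, \eqref{out}, \eqref{out2} and Lemma \ref{wave},
\be\label{rem}
\tau\|h''\|_1+\|\Box h''\|_0\le CR .
\ee
Together with \eqref{out}, this gives the bound for $h$.

Let $\cH$ be the operator acting on $X$ in \eqref{L4}. Multiplying $\cH v$ by $e^{-2\tau u}\p_uv$, and using the elliptic estimate on the cuts, gives $[v]\le C|\cH v|_0$ for large $\tau$. This is where $\vartheta>0$ is used. By \eqref{out2},
\[
\cH X=c+\cO(Da',a')+\cO(\nabla h'',h'').
\]
The first two terms have norm $|\cdot|_0$ at most $C\tau^{-1/2}R$, by \eqref{star}. Lemma \ref{trace} and \eqref{rem} now give
\[
\cH X=v'-\Delta_\g v'',\qquad |v'|_0+|v''|_{3/2}\le C\tau^{-1/2}R .
\]
Thus $\cH(X-v'')=v'-(\cH+\Delta_\g)v''$, and $\cH+\Delta_\g$ has order one. It follows that
\[
|X|_*\le[X-v'']+|v''|_{3/2}\le C\tau^{-1/2}R.\qedhere
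\]
\end{proof}

Let $A_m$ be $1$ plus the $C^m$ norm of the coefficients of $\cP$, and let $\Omega_{t'}=\Omega\cap\{t\le t'\}$.

\begin{proposition}\label{tame}
The operator $\cP$ is a bijection between flat fields $w$ and flat data $f$ on $\Omega$. There is $d$ such that, for all $m$ and all $0<t'\le t_1$,
\be\label{tameest}
\|w\|_{C^m(\Omega_{t'})}\le C_m\big(\|f\|_{C^{m+d}(\Omega_{t'})}+A_{m+d}\|f\|_{C^d(\Omega_{t'})}\big).
\ee
\end{proposition}

\begin{proof}
\textit{Higher derivatives.} Let $Y$ range over $\p_u$, finitely many vector fields spanning $T\Si$, and $s(1+s)^{-1}\p_s$. Put $|v|_{*,m}=\sum_{|\alpha|\le m}\tau^{m-|\alpha|}|Y^\alpha v|_*$ and
\begin{gather*}
\|w\|_{(m)}=\|h\|_{m+1}+|X|_{*,m},\qquad \|f\|_{(m)}=\|F\|_m+|a|_{*,m}+|b|_{m+1/2}+|c|_{m+1/2},\\
E_m=\|h\|_{m+1}+|X|_{m+1}+|DX|_{m+1/2}.
\end{gather*}
By \eqref{star}, $E_m\le C_m\|w\|_{(m)}$. By the trace theorem, each term of $\cP w$ has data norm $\|\cdot\|_{(0)}$ at most $CE_1$ times the $C^2$ norm of its coefficient. The Leibniz rule and interpolation therefore give, for $|\alpha|\le m$,
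\[
\tau^{m-|\alpha|}\big\|[\cP,Y^\alpha]w\big\|_{(0)}\le C_m\sum_{j=1}^mA_{j+2}E_{m+1-j}\le C_m(E_m+A_{m+3}E_0).
\]
Apply \eqref{main} to $Y^\alpha w$. The derivatives of $h$ not controlled in this way contain $\p_s^2$ and are taken near $\cC$. There $g^{ss}>0$, so they are obtained from \eqref{L1} by induction on the number of $s$-derivatives. The result is
\[
\tau^{1/2}\|w\|_{(m)}\le C_m\big(\|f\|_{(m)}+E_m+A_{m+3}E_0\big).
\]
We absorb $E_m$ and bound $E_0$ by \eqref{main}. For $w\in H_\tau^\infty$ and $\tau\ge\tau_m$, where $\tau_m$ depends only on $m$ and the standing bounds, this gives
\be\label{high}
\|w\|_{(m)}\le C_m\tau^{-1/2}\big(\|f\|_{(m)}+A_{m+3}\|f\|_{(0)}\big).
\ee

\textit{Existence.} Let $f$ be smooth with compact support in $\{u\ge0\}$. Write $\cP=\cP_0+\cP_1$, where $\cP_1$ consists of the $X$ terms in \eqref{L1}--\eqref{L3}. The system $\cP_0w=f$ is triangular. One finds $h$ by Lemma \ref{wave}, and then $X$ from a heat equation on $\Si$. The solution is supported in $\{u\ge0\}$ and lies in $H^\infty_\tau$ for all $\tau\ge\tau_0$. The operator $\cP_1$ has compactly supported coefficients, and is bounded in the $(m)$ norms uniformly in $\tau$. By \eqref{high} for $\cP_0$, the series
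\[
w=\sum_{j\ge0}(-\cP_0^{-1}\cP_1)^j\cP_0^{-1}f
\]
converges in the $(m)$ norm for each $m$, once $\tau$ is large enough. Its terms do not depend on $\tau$, so $w$ is a smooth solution supported in $\{u\ge0\}$. Since $w=\cP_0^{-1}(f-\cP_1w)$, it lies in $H^\infty_\tau$ for all $\tau\ge\tau_0$, and \eqref{high} applies with $\tau=\tau_m$.

\textit{Restriction to $\Omega_{t'}$.} A flat field on $\Omega_{t'}$ is a smooth field on $\{t\le t'\}$. Seeley's reflection in the $u$ direction extends it with compact support in $\{u\ge0\}$, boundedly in every $C^m$ and uniformly in $t'$. Extending $f$ in this way gives a solution on $\Omega_{t'}$. It satisfies \eqref{tameest}, by \eqref{high} and the Sobolev inequality. If $\cP w=0$ on $\Omega_{t'}$, extend $w$ instead. The right side of \eqref{main} is then $O(\tau^2e^{-\tau t'})$. Letting $\tau\to\infty$ gives $w=0$ on $\Omega_{t'}$.
\end{proof}

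The proposition applies to the system of Proposition \ref{lin}. One extends $(g,Z)$ to $\bM$, multiplies the coefficients of the $\cO$ terms by a cutoff equal to $1$ on $\Omega$, and uses the same cutoff to interpolate between $\theta_g$ and $1$.

\section{Well-posedness and geometric uniqueness}

We use two facts from \cite{Hamilton}. First, if a smooth tame family of linear maps has a tame family of inverses, that family is smooth tame (Theorem II.3.1.1). Second, if the derivative of a smooth tame map between tame Fr\'echet spaces has a smooth tame family of right inverses, then near each point the map has a smooth tame right inverse (Theorem III.1.1.3). The spaces of flat fields on $\Omega$ are tame. Indeed, reflection in $u$ and $s$ makes them tame direct summands of spaces of fields vanishing to infinite order on the boundary of a compact manifold.

\begin{proposition}\label{existence}
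For admissible data and all small $\e$, the problem \eqref{problem} has a smooth solution on $\cT_{\e,s_0}$, with $\e V<1$.
\end{proposition}

\begin{proof}
Extend $\s_\cN$ to $[0,s_2]$, where $s_0<s_1<s_2$, keeping the data admissible. By Borel's lemma there is a background $g_0$ whose Taylor series along $\cN\cap\{s\le s_2\}$ is that of Lemma \ref{formal}. In \S\ref{setting} take $\e_0$ small, $t_1=\e_0s_2$, and then $\delta$ small. Then $\theta>0$ on $\cC\cap\Omega$, and $\Omega$ is a neighborhood in $M$ of $\cN\cap\{s\le s_1\}$.

Let $g_*$ range over metrics in null gauge which are near $g_0$ and equal to it outside a fixed compact box. Let $k,Z$ be small flat fields on $\Omega$, with $Z|_\cC=0$. Consider the smooth tame map
\be\label{map}
(g_*,k,Z)\longmapsto\big(g_*,\ \cA(g_*+k,Z)-\cA(g_*,0)\big).
\ee
Its second component is flat. By Proposition \ref{tame}, the inverse of the system in Proposition \ref{lin} satisfies tame estimates. It is continuous in $(g,Z)$ by the resolvent identity, and so it is smooth tame. Composing it with \eqref{ansatz} gives a smooth tame family of right inverses for $\cA'$, and hence for the derivative of \eqref{map}. Thus \eqref{map} has a smooth right inverse near $(g_0,0)$.

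The error $y=(0,\mathbf b)-\cA(g_0,0)$ is flat. If $\phi$ is a cutoff equal to $1$ on $[0,1]$, then $\phi(u/\eta)y\to0$ in $C^\infty$ as $\eta\to0$. Fix a small $\eta$, and apply the right inverse to $(g_0,\phi(u/\eta)y)$. We obtain $g=g_0+k$ and $Z$ which solve \eqref{exp} on $\Omega\cap\{u\le\eta\}$.

For small $\e$ this set contains $\cT_{\e,s_1}$. Since $k$ is flat, the differential of $u+\e s$ has squared norm $-2\e+O(\e^2)$ there, so $u+\e s$ is a time function for $g$. The Bianchi identity gives $\Box Z+\Ric_g(Z)=0$. As $Z$ is flat and vanishes on $\cC$, the energy estimate for the Dirichlet problem gives $Z=0$. Hence $\Ric_g=0$ on $\cT_{\e,s_1}$.

Finally, $\Phi_g$ is the identity on $\cC$, and agrees with the identity to infinite order along $\cN$. For small $\e$ it therefore embeds $\cT_{\e,s_0}$ in $\cT_{\e,s_1}$. The metric $\Phi_g^*g$ is vacuum, is in null gauge, and has the Taylor series of $g_0$ along $\cN$. By \eqref{inv} it solves \eqref{problem}. The bound $\e V<1$ holds after decreasing $\e$.
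\end{proof}

For uniqueness, let $g$ be such a solution, with $\e<1$. Extend it to a background with $\e V<1$, and take $\e_0=\e$ and $t_1=\e s_0$ in \S\ref{setting}. Then $\Omega\subset\cT_{\e,s_0}$, and the union of these regions over small $\delta$ is dense in $\cT_{\e,s_0}$.

\begin{lemma}\label{linuniq}
There are $d'$ and $C$ with the following property. If $k$ is a flat symmetric tensor with $k(\p_s,\cdot)=0$, then for $0<t'\le t_1$
\[
\|k\|_{C^0(\Omega_{t'})}\le C\big(\|\Ric'(k)\|_{C^{d'}(\Omega_{t'})}+\|\cB'(k)\|_{C^{d'}(\cC\cap\Omega_{t'})}\big).
\]
\end{lemma}

\begin{proof}
We look for a flat vector field $\xi$, normal to $\cC$ along $\cC$, such that $h=k-\cL_\xi g$ satisfies $\dv\bar h=0$ and \eqref{norm}. Since $\Ric_g=0$, this means that $\Box\xi=\dv\bar k$, that the tangential part of $\xi$ vanishes on $\cC$, and that $\xi_n=g(\xi,n)$ satisfies
\[
2n(\xi_n)+\cO(\xi_n)=k(n,n)+\tfrac12\tr_\g k\quad\text{on }\cC.
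\]
This Dirichlet--Robin problem is solved as in Lemma \ref{wave}, with $J=0$. Put $X=\xi_n|_\cC$. We have $\Ric'(\cL_\xi g)=0$, and $\cB'(\cL_\xi g)$ depends only on $X$. So $(h,X)$ solves the system of Proposition \ref{lin} at $(g,0)$, with $y=(\Ric'(k),\cB'(k))$. It is therefore bounded by \eqref{tameest}.

It remains to bound $\xi$. Since $g(\p_s,\cdot)=-du$, the condition $k(\p_s,\cdot)=0$ reads
\[
g(\p_s\xi,\cdot)=d\xi^u-h(\p_s,\cdot),\qquad\text{and in particular}\quad \p_s\xi^u=\tfrac12h(\p_s,\p_s).
\]
We integrate from $\cC$, where $\xi=Xn$, first for $\xi^u$ and then for the other components. This gives $\|\xi\|_{C^1}\le C\|(h,X)\|_{C^2}$ on $\Omega_{t'}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Existence is Proposition \ref{existence}. Let $g+k$ be a second solution on $\cT_{\e,s_0}$. Then $k(\p_s,\cdot)=0$, and $k$ is flat by Lemma \ref{formal}. The segment from $g$ to $g+k$ consists of metrics in null gauge. By Taylor's formula, $\Ric'(k)$ and $\cB'(k)$ are quadratic in $k$ and its first two derivatives. Let $z(t')=\|k\|_{C^0(\Omega_{t'})}$. Lemma \ref{linuniq}, and interpolation on $\{t\le t'\}$ against the $C^{4(d'+2)}$ norm of $k$, give
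\[
z(t')\le C\|k\|^2_{C^{d'+2}(\Omega_{t'})}\le C'z(t')^{3/2},
\]
with $C'$ independent of $t'$. So at each $t'$ either $z=0$ or $z\ge C'^{-2}$. As $z$ is continuous and $z(0)=0$, we get $k=0$ on $\Omega$, and hence on $\cT_{\e,s_0}$.

For the dependence on the data, return to the proof of Proposition \ref{existence}, and extend $\s_\cN$ by a fixed linear extension operator. The map taking smooth fields to their Taylor series along $\cN\cap\{s\le s_2\}$ is a continuous linear surjection of Fr\'echet spaces, so it is open. Hence the formal solutions of all nearby data are realized by metrics $g_*$ near $g_0$, and convergent sequences of data by convergent sequences $g_*$. By Borel's lemma with a parameter, smooth curves of data are locally realized by smooth curves $g_*$. Apply the same right inverse of \eqref{map}, with the same $\eta$ and $\e$, and then pass to the associated gauge. These operations are smooth. By uniqueness, the result does not depend on the choice of $g_*$.
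\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
The null boundary is generated by null geodesics normal to the corner. So $\Phi_g$ is a diffeomorphism from a neighborhood of $\Si$ in $M$ onto a neighborhood of the corner. If $g_1=\Psi^*g_2$ and $\psi=\Psi|_\Si$, then by construction
\[
\Psi\circ\Phi_{g_1}(u,s,x)=\Phi_{g_2}(u,s,\psi(x)).
\]
Hence $\mathsf D(g_1)=\psi^*\mathsf D(g_2)$, and the induced map is well defined. Conversely, suppose the data are so related, and let $\psi$ act on $M$ through the last factor. Then $\Phi_{g_1}^*g_1$ and $\psi^*\Phi_{g_2}^*g_2$ solve the same problem \eqref{problem} for small $s_0$. They agree near $\Si$ by Theorem \ref{exist}, so $\Phi_{g_2}\circ\psi\circ\Phi_{g_1}^{-1}$ is an isometry of germs. Finally, every germ of data, with $N=r_0=1$, is admissible for small $s_0$. The solution of \eqref{problem} has unit lapse and zero shift on $\cC$. Its associated gauge is therefore the identity, and it realizes the data.
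\end{proof}

\section{Tubes of prescribed radius}

We linearize at $g_M$, with $\dot\s=\dot r=\dot\beta=\dot W=0$ on $\cC$. Then $\dot r\equiv0$ by \eqref{E1}. A prime now denotes $\p_r=\p_s$. Let $Y$ be a normalized spherical harmonic of degree $l\ge2$, and put $\mu=l(l+1)$ and $\nu=\mu-2$. Let $Y_{AB}$ be its trace-free Hessian on the unit sphere, whose divergence is $-\frac12\nu\,dY$. The corresponding even parity component of a perturbation is
\[
\dot\s=J\,Y_{AB},\qquad \dot W=w\,\mathrm{grad}\,Y,\qquad\dot\zeta=r^{-2}P\,dY,\qquad\dot V=vY,
\]
where $J,w,P,v$ are functions of $(u,r)$, and $J=w=0$ at $r=1$. The variation of $\thb$ is $-(\mu w+v/r)Y$. That of the trace-free part of $\chib$ is $r^2(\frac12\p_uJ+w-\frac14J')Y_{AB}$. The definition of $\zeta$, equation \eqref{E2} and the trace of \eqref{E3} give
\be\label{rad}
w'=-2r^{-4}P,\qquad P'=-\tfrac14\nu r^2J',\qquad (rv+\mu r^2w)'=\tfrac14\mu\nu J-\mu r^{-2}P .
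\ee
Thus $P$ and $v|_{r=1}$ determine the perturbation, and $v'=\mu P-v$ at $r=1$. The trace-free part of \eqref{E3} is
\[
\cE:=\big(\tfrac12r\p_uJ+rw-\tfrac14rJ'\big)'-\tfrac14J'+r^{-3}P=0 .
\]
Put $B=rP'-P$. Using \eqref{rad}, one finds
\[
\nu r^4\cE'=-2r^2\p_uB'+r^2B''-2rB'-\nu B,\qquad \nu\,\cE|_{r=1}=-2\p_uP'+B'-\nu P .
\]
Adding the linearizations of \eqref{E4} and \eqref{E5} at $r=1$, we see that the linearized vacuum equations are equivalent to \eqref{rad} together with
\begin{gather}
2r^2\p_uB'=r^2B''-2rB'-\nu B\qquad\text{for }r\ge1,\label{Beq}\\
2\p_uP'=B'-\nu P,\qquad \p_uv=\tfrac12\mu v-\mu P,\qquad \p_uP=-\tfrac12\mu P+P'+\tfrac12v\qquad\text{at }r=1.\label{bdy}
\end{gather}

\begin{proof}[Proof of Theorem \ref{ill}]
(1) Look for solutions proportional to $e^{\lambda u}$, with $\frac12\nu\le\lambda\le\frac12\mu$. Equation \eqref{Beq} is solved by
\[
B=\sum_{j=0}^{l-1}b_jr^{-j},\qquad b_0=1,\qquad b_{j+1}=\frac{\nu-j(j+3)}{2\lambda(j+1)}\,b_j .
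\]
The sum terminates because $\nu=(l-1)(l+2)$. We have $0\le(j+1)b_{j+1}\le b_j$. So $B(1)\ge1$, each derivative of $B$ is bounded uniformly in $l$, and $\alpha=-B'(1)/B(1)$ lies in $[0,1]$. The function $B$ determines $P$ once $P(1)$ is chosen. The first equation in \eqref{bdy} becomes
\[
P'(1)=-\varrho P(1),\qquad\varrho=\frac{\nu-\alpha}{2\lambda+\alpha}\in[0,1],
\]
and holds for $P(1)=-B(1)/(1+\varrho)$. The third gives $v(1)=(2\lambda+\mu+2\varrho)P(1)$. The second then reduces to
\[
(\mu-2\lambda)(2\lambda+\mu+2\varrho)=2\mu .
\]
The left side is continuous in $\lambda$. It vanishes at $\lambda=\frac12\mu$, and is at least $4\mu-4>2\mu$ at $\lambda=\frac12\nu$. So there is a root $\lambda_l$ strictly between the two. Call the resulting solution $\dot g_l$. At $u=0$ it has $|v(1)|\ge1$, and every $C^k$ norm of its initial data on $\{s\le s_0\}$ is bounded by a power of $l$.

(2) The sum over $l$ of the initial data of $e^{-l}\dot g_l$ is smooth. Suppose it had a smooth solution near $\Si$, with zero data on $\cC$. Each component would solve \eqref{Beq}--\eqref{bdy}. For fixed $l$, this system has at most one solution with given initial data on a region $\{r+\frac12u\le1+\eta\}$. Indeed, \eqref{Beq} transports $B'$ from $u=0$ along the lines $r+\frac12u=\text{const}$. Also $B=(P'-P)|_{r=1}+\int_1^rB'$, and \eqref{bdy} is an ODE for $(P',v,P)|_{r=1}$ with source $B'$. Gronwall's inequality in the supremum norm gives uniqueness. The components are therefore $e^{-l}\dot g_l$. For any $u>0$, the Fourier coefficients of $\dot V$ on the cut are then at least $e^{\lambda_lu-l}$ in size. These are unbounded, a contradiction.

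(3) Take $\e$ from Theorem \ref{exist} at the data of $g_M$. Choose a smooth curve of admissible data $(\bI,\bB)$ through these, tangent to the data of $\dot g_l$. It gives a smooth curve of solutions $g_a$, with $g_a=g_M$ at $a=0$. By Lemmas \ref{formal} and \ref{linuniq}, $\p_ag_a|_{a=0}=\dot g_l$ on $\cT_{\e,s_0}$. Hence
\[
\lim_{a\to0}\frac{\sup_\cC|V_a-1|}{\|\mathbf d(g_a)-\mathbf d(g_M)\|_{C^k}}\ \ge\ C_k^{-1}\,l^{-C_k}e^{\lambda_l\e s_0},
\]
and the right side tends to infinity with $l$.
\end{proof}

\section{Appendix}

\subsection{The trace lemma}\label{apptrace}
We prove Lemma \ref{trace}, using the calculus of pseudodifferential operators with a parameter \cite[Appendix C]{BS}. Its constants involve finitely many derivatives of the coefficients. Work in coordinates $(t,s,x)$. By a partition of unity, it suffices to treat a scalar component $\psi$ of $h$, supported near $\cC$ over a chart of $\Si$, and $v=p\,\p\psi|_\cC$. Here $p$ is a coefficient and $\p$ is a coordinate derivative. (Undifferentiated terms go into $v'$ by the trace theorem.) Extend the metric from the chart to $x\in\bR^2$, and put $R=\tau\|\psi\|_1+\|\Box\psi\|_0$.

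Since $g^{ss}>0$, the equation gives $\|\rho^{-1}\p_s^2\psi\|_0\le C\tau^{-1}R$. Here and below, tangential operators are conjugated by $e^{\tau t}$. Also $|\p_s\psi|_{-1/2}^2\le2\|\p_s\psi\|_0\|\rho^{-1}\p_s^2\psi\|_0$. With the trace theorem for the tangential derivatives, this gives
\be\label{weak}
|\p\psi|_{-1/2}\le C\tau^{-1}R .
\ee

Next contract the stress-energy tensor of a function $\phi$ with $e^{-2\tau t}n$, and integrate. The boundary integrand is $\frac12(|n\phi|^2+|T\phi|^2-|D\phi|_\g^2)$. Since $\tau|\phi|_0\le|\p_t\phi|_0$, we obtain
\be\label{rellich}
|\phi|_1+|\p_s\phi|_0\le C_0|D\phi|_0+C\tau^{-1/2}\big(\tau\|\phi\|_1+\|\Box\phi\|_0\big).
\ee
Let $k$ be the variable dual to $x$. Let $\Theta$ be a tangential Fourier multipl,ier of order zero with parameter, equal to $1$ for $|k|\le\eta\rho$ and to $0$ for $|k|\ge2\eta\rho$. Fix $\eta$ small compared with $C_0^{-1}$. The operator $(g^{ss})^{-1}\Box$ contains $\p_s^2$ with coefficient $1$, so its commutator with $\Theta$ has order one. Hence $\|\Box\Theta\psi\|_0\le CR$. For $\phi=\Theta\psi$, the first term on the right of \eqref{rellich} is absorbed by the left side. Thus
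\[
|\Theta\,\p\psi|_0\le C\tau^{-1/2}R .
\]

On the support of $1-\Theta$ the operator $\Delta_\g$ is elliptic. Let $v''$ be the result of applying to $\p\psi|_\cC$ the operator with symbol
\[
p\,(1-\Theta)\big/\g^{AB}k_Ak_B,
\]
which has order $-2$. Then $v'=v+\Delta_\g v''$ is the sum of $p\,\Theta\,\p\psi$ and an operator of order $-1$ applied to $\p\psi$. By \eqref{weak}, $|v''|_{3/2}\le C\tau^{-1}R$ and $|v'|_0\le C\tau^{-1/2}R$. Finally, multiply $v''$ by a cutoff supported in the chart and equal to $1$ on the support of $\psi$. The commutator of this cutoff with $\Delta_\g$ has order one, so its contribution can be included in $v'$.\qed

\subsection{Linearization of the expansion}
Let $\Gamma^\mu_{\alpha\nu}$ be the Christoffel symbols of $g$. Since $L_A=0$ along the cuts, $\theta_g=-\g^{AB}\Gamma^\mu_{AB}L_\mu$. The fields $\g$ and $L_\mu$ depend algebraically on $g$, so
\be\label{th1}
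\theta'(h)=\tfrac12\g^{AB}(\nabla_Lh)(\p_A,\p_B)-\g^{AB}(\nabla_Ah)(L,\p_B)+\cO(h).
\ee

The variation $\cL_{Xn}g$ has the same effect as moving the embedding of $\cC$ with velocity $\xi=Xn$, keeping $g$ fixed. Write $\theta_g=-g(H,L)$, where $H$ is the mean curvature vector of the cut. The variation of $H$ is $(\Delta_\g X)n+\cO(DX,X)$, and $g(n,L)=N_g^{-1}$. Varying the relations $g(L,L)=g(L,\p_A)=0$ shows that $\dot L=\lambda L+\cO(DX,X)$ for some function $\lambda$. Varying $g(L,\p_u)=-1$ then gives
\[
\lambda=g(L,\nabla_{\p_u}\xi)+\cO(DX,X)=N_g^{-1}\p_uX+\cO(DX,X).
\]
Therefore
\be\label{th2}
\theta'(\cL_{Xn}g)=N_g^{-1}\big(\theta_g\,\p_uX-\Delta_\g X\big)+\cO(DX,X).
\ee
Neither formula uses the field equations. The variation of $r_g$ under \eqref{ansatz} is $\cO(h,X)$. So the variation of $r_g\theta_g$, multiplied by $N_g/r_g$, is the left side of \eqref{L4}.

\end{document}
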